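\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\bbE}{\mathbb E}\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\title[Exact relaxation rate of FA1f]{The exact relaxation rate of the Fredrickson--Andersen one spin facilitated model out of equilibrium}
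\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Fredrickson--Andersen one spin facilitated model (FA1f) at an arbitrary vacancy density $q\in(0,1)$, started from a law $\nu$ different from the reversible measure $\mu$. On every infinite connected graph of polynomial growth, convergence to $\mu$ is exponential as soon as the distance from a given site to the nearest vacancy has an exponential moment. Our main result identifies the rate. If the graph satisfies the isoperimetric inequality of its dimension $D>1$, and the filled regions of $\nu$ have sublinear size, then local functions relax at least at the rate given by the equilibrium spectral gap $\gamma$, and this is optimal. On $\bbZ^d$, $d\ge2$, for every non-trivial Bernoulli initial law, we obtain the expansion $\bbE_\nu f(\sigma_t)=\mu(f)+a(\nu)b(f)e^{-\gamma t}+O(e^{-\gamma't})$ with $\gamma'>\gamma$. This expansion is false on $\bbZ$.
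\end{abstract}

\maketitle

\section{Introduction}

The FA1f model \cite{FA} is the simplest of the kinetically constrained spin models used to describe glassy dynamics. Each vertex of a graph is empty or filled. A vertex with at least one empty neighbour is resampled at rate one, and becomes filled with probability $p$ and empty with probability $q=1-p$. The Bernoulli($p$) product measure $\mu$ is reversible. However, the completely filled configuration is frozen, the process is not attractive, and there is no logarithmic Sobolev inequality uniform in the volume.

The stationary process has a positive spectral gap $\gamma$ for every $q>0$ \cite{CMRT,CMRT2}. The initial laws $\nu$ of physical interest, such as a Bernoulli($p'$) measure with $p'\ne p$ (a \emph{quench}), are singular with respect to $\mu$, so the spectral theorem does not apply to them. One would like to know whether
\begin{equation}\label{basic}
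\bbE_\nu f(\sigma_t)\longrightarrow\mu(f)
\end{equation}
for local $f$, and whether the time scale of this convergence is the equilibrium relaxation time $1/\gamma$.

Blondel, Cancrini, Martinelli, Roberto and Toninelli \cite[Theorem 2.1]{BCMRT} proved \eqref{basic} for $q>1/2$ on graphs with polynomial growth of degree $D$. They assume that the distance to the nearest vacancy has an exponential moment, uniformly in space. Their bound is $e^{-t/c}$ if $D=1$ and $e^{-[t/(c\log t)]^{1/D}}$ if $D>1$. For $q$ close to $1$, exponential convergence was obtained by Mountford and Valle \cite{MV}, even from a single vacancy, and by Hartarsky and Toninelli \cite{HT} for general constraints on $\bbZ^d$. Convergence for all $q$, and its exponential speed, are Conjectures 1 and 2 of Martinelli, Shapira and Toninelli \cite{MST}. G{\l}uchowski and Menz \cite{GM} treat the model with added noise. These results do not identify the rate.

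Here we determine the rate, for every $q\in(0,1)$. On $\bbZ^d$ with $d\ge2$, and on graphs with similar isoperimetry, the error in \eqref{basic} is at most $e^{-\gamma t+o(t)}$. This holds after any quench, and from any configuration whose filled regions are of sublinear size. The constant $\gamma$ cannot be improved. For translation invariant initial laws on $\bbZ^d$ we remove the $o(t)$ and find the leading term. Along the way we obtain exponential convergence in the whole setting of \cite{BCMRT}, with no restriction on $q$.

The paper is organized as follows. Section \ref{notation} contains the statements. In Section \ref{finite} we reduce the problem to an $L^2(\mu)$ estimate. As in \cite{BCMRT}, we use a logarithmic Sobolev inequality on configurations with well spread vacancies. We need it only during one time interval of polylogarithmic length, and this is why nothing is lost in the rate. Section \ref{persistence} extends the persistence estimate \cite[Proposition 4.1]{BCMRT} to all $q$. It builds on the relative entropy method of Holley and Stroock \cite{HS}, which was adapted to one-dimensional constrained models in \cite{MST}. The additional ingredient is a bound on the entropy flux that is linear in the dissipation. The main theorem is proved in Section \ref{proofmain}. In Section \ref{spectrum} we show that the bottom of the spectrum on $\bbZ^d$ is a single band, in the spirit of the work of Minlos \cite{Mi} on the high temperature Ising model, and we deduce the exact asymptotics.

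\section{Notation and Results}\label{notation}

\subsection{The graph}
Let $\cG=(V,E)$ be an infinite connected graph with distance $d(\cdot,\cdot)$ and a fixed vertex $o$. We write $\cN_x$ for the set of neighbours of $x$, $B(x,r)$ for closed balls, and $\partial A$ for the outer vertex boundary of $A$. We always assume \emph{$(k,D)$-polynomial growth}, that is, $|B(x,r)|\le kr^D$ for all $x$ and all $r\ge1$. For the sharp rate we also assume that
\begin{equation}\label{iso}
D>1\qquad\text{and}\qquad|\partial A|\ge\iota|A|^{1-1/D}\quad\text{for all finite }A\subset V,
\end{equation}
for some $\iota>0$. This holds for $\bbZ^d$ with $D=d\ge2$, and for all Cayley graphs with polynomial growth of degree $D\ge2$ \cite{CSC}.

\subsection{The probability space}
Fix $q\in(0,1)$ and $p=1-q$. Let $\mu$ be the Bernoulli($p$) product measure on $\Omega=\{0,1\}^V$. A site $x$ with $\sigma(x)=0$ is called empty, or a zero. We set $\Omega_\Lambda=\{0,1\}^\Lambda$, and denote by $\mu_\Lambda$ and $\Var_\Lambda$ the mean and the variance with respect to the variables in $\Lambda$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|_2$ refer to $L^2(\mu)$. Unless otherwise stated, $c$ and $C$ are positive constants that depend only on $q,k,D$ and may vary between occurrences.

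\subsection{The Markov process}
The FA1f process $\sigma_t$, with semigroup $P_t$, has generator
\[
\cL f=\sum_{x\in V}c_x\,(\mu_xf-f),\qquad c_x(\sigma)=1-\prod_{y\in\cN_x}\sigma(y).
\]
Set $\cD_B(f)=\sum_{x\in B}\mu(c_x\Var_xf)$ and $\cD=\cD_V$. The \emph{spectral gap} $\gamma$ is the infimum of $\cD(f)/\Var(f)$ over non-constant local $f$. We use two known facts about equilibrium. The first is that $\gamma>0$; see \cite{CMRT,CMRT2}, or let $\Lambda\uparrow V$ in \cite[Theorem 6.1]{BCMRT}. The second is the positivity of the gap of the East model \cite{AD,CMRT}: there is $\gamma_E=\gamma_E(q)>0$ such that, for all $n$ and all $F$ on $\{0,1\}^n$,
\begin{equation}\label{east}
\gamma_E\Var(F)\le\sum_{i=1}^n\mu\big((1-\sigma(i+1))\Var_iF\big),\qquad\sigma(n+1):=0 .
\end{equation}

Let $\Lambda$ be a finite set or $V$ itself. Put $c^\Lambda_x=c_x$ if $B(x,1)\subset\Lambda$, and $c_x^\Lambda=1$ otherwise. These constraints define a $\mu$-reversible process $\sigma_t^\Lambda$ on $\Omega$, with semigroup $P_t^\Lambda$. Its restriction to $\Lambda$ is the FA1f chain with empty boundary condition. Define
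\[
\xi^x_\Lambda(\sigma)=d\big(x,\{y:\sigma(y)=0\}\cup\Lambda^c\big),\qquad\xi^x=\xi^x_V .
\]
A legal flip changes $\xi_\Lambda^x$ by at most one.

All processes are built from the same Poisson clocks and coins. A \emph{chain of length $r$ from $x$} is a self-avoiding path $x=x_1,\dots,x_r$ whose clocks ring at increasing times, or at decreasing times. In the time interval $[0,s]$,
\begin{equation}\label{chain}
\bbP(\text{there is a chain of length $r$ from $x$})\le2(ks)^r/r!\,,
\end{equation}
and this is at most $2e^{-r}$ if $r\ge vs$, where $v=e^2k$. In the absence of such a chain, $\sigma_s^\Lambda(x)$ is determined by the initial values, constraints, clocks and coins in $B(x,r)$. Similarly, $\xi^x_\Lambda$ can increase by $r$ only if there is a chain of length $r$ from the zero that was initially nearest to $x$.

\subsection{Main Results}
We say that a probability measure $\nu$ on $\Omega$ has \emph{sublinear holes} if
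\begin{equation}\label{holes}
\lim_{r\to\infty}\frac1r\log\nu\Big(\max_{x\in B(o,r)}\xi^x>\varepsilon r\Big)=-\infty\qquad\text{for every }\varepsilon>0 .
\end{equation}

\begin{Theorem}\label{main}
Let $q\in(0,1)$ and let $\cG$ have $(k,D)$-polynomial growth.
\begin{enumerate}
\item[(i)] There is $c=c(q,k,D)>0$ such that, for every $\nu$, every $t\ge0$ and every $f$ supported in $B(o,ct)$,
\[
|\bbE_\nu f(\sigma_t)-\mu(f)|\le c^{-1}\|f\|_\infty\big(e^{-ct}+\nu(\xi^o>ct)\big).
\]
\item[(ii)] If \eqref{iso} holds and $\nu$ has sublinear holes, then for every local $f$
\[
\limsup_{t\to\infty}\frac1t\log|\bbE_\nu f(\sigma_t)-\mu(f)|\le-\gamma .
\]
If moreover $\nu$ is Bernoulli$(p')$ with $p<p'<1$ and $f=\sigma(o)$, the limit exists and equals $-\gamma$.
\end{enumerate}
\end{Theorem}

\begin{Theorem}\label{exact}
Let $q\in(0,1)$ and $\cG=\bbZ^d$, $d\ge2$. There are $\gamma'>\gamma$ and a linear functional $b$ on local functions, with $b(\sigma(0))=1$, such that the following holds. For every translation invariant $\nu$ with sublinear holes there is a number $a(\nu)$ such that, for every local $f$,
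\[
\bbE_\nu f(\sigma_t)=\mu(f)+a(\nu)\,b(f)\,e^{-\gamma t}+O(e^{-\gamma't}).
\]
If $\nu$ is Bernoulli$(p')$ and $z=(p'-p)/q$ lies in $(-1,1)$, then $a(\nu)=\sum_{n\ge1}a_nz^n$, where $a_n=a_n(q,d)\ge0$ and $a_1>0$.
\end{Theorem}

\begin{remark}
The hypothesis of \cite{BCMRT} is that $\sup_x\nu(\theta^{\xi^x})<\infty$ for \emph{some} $\theta>1$. By (i) this gives exponential convergence for all $q$ and $D$. Part (i) also contains Conjectures 1 and 2 of \cite{MST}. If the same moment condition holds for \emph{every} $\theta$, then $\nu$ has sublinear holes. Under \eqref{iso} balls grow superlinearly, so this covers all Bernoulli($p'$) measures with $p'\in[0,1)$. A Dirac mass $\delta_\eta$ has sublinear holes when $\eta$ has a zero and $\xi^x(\eta)=o(d(o,x))$.
\end{remark}

\begin{remark}\label{needed}
The hypothesis of \cite{BCMRT} alone does not give the rate $\gamma$. On $\bbZ$, the rate after a quench tends to $0$ as $p'\to1$. On every $\bbZ^d$ there are laws satisfying that hypothesis with an arbitrarily small rate. Both facts are proved in Section \ref{dual}.
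\end{remark}

\begin{remark}
The amplitude $a(\nu)$ is positive for $p<p'<1$. If $q>1/2$, it is non-zero for all but finitely many $p'\in[0,1)$. We do not prove that it is non-zero for every $p'\ne p$. Nor do we know whether the upper bound in (ii) needs \eqref{iso} once \eqref{holes} is assumed.
\end{remark}

\section{Reduction to an equilibrium estimate}\label{finite}

Fix $M\ge v$, let $t$ be large, and set $\Lambda=B(o,4Mt)$. If $g$ is supported in $B(o,Mt)$, then \eqref{chain} with $r=\lceil2Mt\rceil$ gives
\begin{equation}\label{speed}
\|P_sg-P_s^\Lambda g\|_\infty\le e^{-Mt}\|g\|_\infty,\qquad s\le t .
\end{equation}
In Proposition \ref{drift} we shall find $\theta>1$ and $\lambda>0$, depending only on $q,k,D$, such that
\begin{equation}\label{lyap}
\bbE_\eta\,\theta^{\xi_\Lambda^x(\sigma^\Lambda_s)}\le C\big(1+\theta^{\xi_\Lambda^x(\eta)}e^{-\lambda s}\big)\qquad\text{for all }x,\eta,s .
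\end{equation}
Its proof uses nothing from the present section except Lemma \ref{paths}. Fix $\kappa\ge1$ with $e^{\lambda\kappa}\ge\theta^2$, and set
\[
\ell=\lceil\log^2t\rceil,\qquad T=\kappa\ell,\qquad N_r(\sigma)=|\{x:\xi^x_\Lambda(\sigma)>r\}|,\qquad N=N_\ell .
\]
Thus $N$ measures the volume of the large filled regions. The next result says that a Lyapunov function which brings $N$ below $\sqrt t$ allows us to bound a pointwise value by an $L^2$ norm.

\begin{Proposition}\label{reduction}
Fix $\beta>0$ and let $t$ be large enough, depending on $M$ and $\beta$. Assume that $U:\Omega_\Lambda\to[0,\infty)$ satisfies
\begin{equation}\label{U}
\bbE_\eta e^{U(\sigma^\Lambda_T)}\le\exp\big\{U(\eta)-\beta T+t^{1/4}\one_{N(\eta)\le\sqrt t}\big\}\qquad\text{for all }\eta .
\end{equation}
Then, for $0\le u\le s\le t$, all $\eta$ and all functions $g$ on $\Omega_\Lambda$,
\[
|P^\Lambda_sg(\eta)|\le e^{t^{4/5}}\|P^\Lambda_{s-u}g\|_2+\|g\|_\infty\Big(e^{U(\eta)-\beta u+2t^{11/12}}+e^{-t^{7/6}}\Big).
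\]
\end{Proposition}

In the rest of this section we write $\sigma_s$ and $\xi^x$ for $\sigma_s^\Lambda$ and $\xi^x_\Lambda$.

\subsection{Preliminary estimates}

\begin{Lemma}\label{paths}
Let $B$ be a connected set of $n$ sites and let $F$ be local.
\begin{enumerate}
\item[(a)] For distinct $y,z\in B$, $\mu(\one_{\sigma(z)=0}\Var_yF)\le\gamma_E^{-1}\cD_B(F)$.
\item[(b)] If the event $\cE$ depends only on $\sigma_B$ and forces a zero in $B$, then
\[
\mu(\one_\cE F^2)\le Cn\,\mu(\cE)\mu(F^2)+Cn^2\cD_B(F).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Join $y$ to $z$ by a self-avoiding path in $B$, and let $\Gamma$ be this path without $z$. Use $\mu_\Gamma(\Var_yF)\le\Var_\Gamma F$ and then \eqref{east}.

(b) Let $z\in B$ and $B'=B\setminus\{z\}$. Writing $F=\mu_{B'}F+(F-\mu_{B'}F)$, we get
\[
\mu(\one_\cE\one_{\sigma(z)=0}F^2)\le2q^{-1}\mu(\cE)\mu(F^2)+2\mu(\one_{\sigma(z)=0}\Var_{B'}F).
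\]
Now use $\Var_{B'}F\le\sum_{y\in B'}\mu_{B'}(\Var_yF)$ and (a), and sum over $z$.
\end{proof}

\begin{Lemma}\label{erosion}
Let $r\ge\ell$ be an integer and $s\in[\kappa r,2\kappa r]$. For every initial configuration $\eta$ there is a random variable $J\ge0$, which is a function of $\sigma_s$, such that
\[
N_r(\sigma_s)\le N_{2r}(\eta)+Cr^DJ,\qquad\bbP_\eta(J\ge j)\le e^{-cjr}\quad\text{for all }j\ge0 .
\]
In particular $\bbE_\eta e^J\le2$ for large $t$.
\end{Lemma}

\begin{proof}
Let $Y=\{x:\xi^x(\eta)\le2r,\ \xi^x(\sigma_s)>r\}\subset\Lambda$, $r'=\lceil2v\kappa r\rceil$ and $R=r+r'$. Let $J$ be the largest number of points of $Y$ at mutual distances greater than $2R$. Then $|Y|\le k(2R)^DJ$, which is the first inequality.

For $x$ with $\xi^x(\eta)\le2r$, let $\cE_x$ be the event that either $\xi^x(\sigma_s)>r$ or a chain of length $r'$ starts in $B(x,r)$. This event is determined by the clocks and coins in $B(x,R)$. By \eqref{lyap} and \eqref{chain} its probability is at most $C\theta^{-r}+2kr^De^{-r}$. By independence, for integer $j$,
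\[
\bbP_\eta(J\ge j)\le\big[|\Lambda|\,(C\theta^{-r}+2kr^De^{-r})\big]^j .
\]
This is at most $e^{-cjr}$, because $|\Lambda|$ is polynomial in $t$ and $r\ge\log^2t$.
\end{proof}

\begin{Lemma}\label{smooth}
There is a time $S\le C\ell^{3D+1}$ such that, for all $\eta$ and all $g$ on $\Omega_\Lambda$,
\[
\bbE_\eta\Big[|g(\sigma_S)|\,;\ \frac1S\int_0^SN(\sigma_s)\,ds\le t^{3/4}\Big]\le e^{C\ell t^{3/4}}\|g\|_2 .
\]
\end{Lemma}

\begin{proof}
Let $F$ be a function on $\Omega_\Lambda$. The logarithmic Sobolev inequality for product measures (see e.g.\ \cite{DSC}) reads $\Ent(F^2)\le C\sum_{x\in\Lambda}\mu(\Var_xF)$. Fix $x\in\Lambda$ and let $B=B(x,\ell)$. If $B$ contains a site $z\notin\Lambda$, then $F$ does not depend on $\sigma(z)$, and Lemma \ref{paths}(a) gives $\mu(\Var_xF)\le C\cD_B(F)$. If $B\subset\Lambda$, then
\begin{align*}
\mu(\Var_xF)&\le\sum_{z\in B\setminus\{x\}}\mu(\one_{\sigma(z)=0}\Var_xF)+\mu(\one_{B\setminus\{x\}\text{ filled}}\,F^2)\\
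&\le C\ell^{2D}\cD_B(F)+C\ell^Dp^\ell\mu(F^2)+\mu(\one_{\xi^x>\ell}F^2).
\end{align*}
Here we applied Lemma \ref{paths}(b) to the event that $x$ is the only zero of $B$. Summing over $x$, we find $K=C\ell^{3D}$ and $W=C(1+N)/K$ such that
\begin{equation}\label{lsi}
\Ent(F^2)\le K\big[\cD(F)+\mu(WF^2)\big].
\end{equation}

Define $h_s\ge0$ on $\Omega_\Lambda$ by $\mu(h_sg)=\bbE_\eta[g(\sigma_s)\exp\{-\int_0^sW(\sigma_u)du\}]$, and let $m(s)=\log\|h_s\|_2^2$. The Dirichlet form of the chain in $\Lambda$ dominates $\cD$. By the Feynman--Kac formula, \eqref{lsi}, Jensen's inequality and $\mu(h_s)\le1$,
\[
m'(s)\le-\frac2K\,\frac{\Ent(h_s^2)}{\|h_s\|_2^2}\le-\frac2K\log\frac{\|h_s\|_2^2}{\mu(h_s)^2}\le-\frac2K\,m(s).
\]
Take $S=K\ell$. Since $m(0)\le C|\Lambda|$, we get $m(S)\le C|\Lambda|e^{-2\ell}\le1$. On the event in the statement, $\int_0^SW(\sigma_u)du\le C\ell t^{3/4}$. We conclude by the Cauchy--Schwarz inequality.
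\end{proof}

\subsection{Proof of Proposition \ref{reduction}}
Let $n_*=\max\{0,\lfloor(u-S)/T\rfloor\}$. For $0\le n<n_*$ set $s_n=(n+1)T+S\le u$. Call $n$ \emph{good} if the time average of $N$ over $[s_n-S,s_n]$ is at most $t^{3/4}$.

The event that $n$ is the first good index is determined at time $s_n$. By the Markov property and Lemma \ref{smooth}, its contribution to $P_s^\Lambda g(\eta)$ is bounded in absolute value by
\[
e^{C\ell t^{3/4}}\|P^\Lambda_{s-s_n}g\|_2\le e^{C\ell t^{3/4}}\|P^\Lambda_{s-u}g\|_2 .
\]
The sum over $n$ gives the first term in the proposition. It remains to bound the probability that no index is good.

Suppose that $N(\eta)\le\sqrt t$ and let $w\in[T,T+S]$. Divide $[0,w]$ into $\lfloor w/T\rfloor$ equal steps, and apply Lemma \ref{erosion} with $r=\ell$ to each step. Since $N_{2\ell}\le N$,
\[
\bbE_\eta\exp\{N(\sigma_w)/(C\ell^D)\}\le e^{\sqrt t}\,2^{1+S/T}\le e^{2\sqrt t}.
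\]
By Jensen's inequality, the same bound holds with $N(\sigma_w)$ replaced by its average over $w\in[T,T+S]$. Now use Markov's inequality and the Markov property. On $\{N(\sigma_{nT})\le\sqrt t\}$, given the past up to time $nT$, the index $n$ fails to be good with probability at most $e^{-t^{2/3}}$.

Let $X$ be the number of $n<n_*$ with $N(\sigma_{nT})\le\sqrt t$. Select such indices successively, each time taking the first one that exceeds the previous one by at least $1+S/T$. If $X>t^{2/3}$, at least $\sqrt t$ indices are selected. By the strong Markov property,
\[
\bbP_\eta(X>t^{2/3},\text{ no index is good})\le e^{-t^{7/6}}.
\]
Finally, iterating \eqref{U} and using $U\ge0$ gives $\bbE_\eta e^{\beta n_*T-t^{1/4}X}\le e^{U(\eta)}$. Hence
\[
\bbP_\eta(X\le t^{2/3})\le e^{U(\eta)-\beta n_*T+t^{11/12}}\le e^{U(\eta)-\beta u+2t^{11/12}},
\]
and the proof is complete.\qed

\section{Persistence of zeros at every density}\label{persistence}

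In this section $\Lambda$ is any finite set or $V$, and no constant depends on it. The letter $\ell$ now denotes a free integer parameter.

\begin{Proposition}\label{drift}
For every $q\in(0,1)$ there are $\theta>1$ and $\lambda,C>0$, depending only on $q,k,D$, such that \eqref{lyap} holds.
\end{Proposition}

\subsection{A local entropy estimate}
The next lemma has two parts. A ball in equilibrium stays close to equilibrium for a long time, whatever lies outside it. A ball that contains a zero cannot remain in an atypical state for long.

\begin{Lemma}\label{entropy}
There are an integer $m\ge2$ and $c>0$ such that the following holds for all large $\ell$, uniformly in $y\in V$, $s\ge0$ and the initial law $\nu$. Write $\nu_s=\nu P_s^\Lambda$.
\begin{enumerate}
\item[(a)] If $\nu$ and $\mu$ have the same marginal on $B(y,\ell^m)$, and $\cE$ depends only on $B(y,2\ell)$, then $\nu_s(\cE)\le\mu(\cE)+(1+s)e^{-c\ell}$.
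\item[(b)] If $\cE$ depends only on $B(y,\ell)$ and forces a zero in this ball, then
\[
\int_0^s\nu_u(\cE)\,du\le\ell^m\big(1+s\mu(\cE)+se^{-c\ell}\big).
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $B_j=B(y,2j\ell)$, and let $F_j^2$, with $F_j\ge0$, be the density with respect to $\mu$ of the marginal of $\nu_s$ on $B_j$. Set
\[
H_j=\mu(F_j^2\log F_j^2),\qquad I_j=\cD_{B(y,2j\ell+1)}(F_{j+1}).
\]
Note that $0\le H_j\le C|B_j|$ and $0\le I_j\le|B_{j+1}|$. Assume for the moment that $\nu\ge\varepsilon\mu$ for some $\varepsilon>0$, so that all $F_j$ are positive. We claim that, for some $K=C\ell^{D+4}$ and all $j\ge1$,
\begin{equation}\label{balance}
\frac{d}{ds}H_j\le-4I_{j-1}+K(I_j-I_{j-1})+C|B_j|e^{-c\ell}.
\end{equation}

For $x\in B_j$ and $\omega\in\Omega_{B_j\setminus\{x\}}$, let $(\omega,i)$ be the event that $\sigma$ agrees with $\omega$ and $\sigma(x)=i$. Let $\cE$ be an event that depends only on $B_{j+1}\setminus\{x\}$. The triangle inequality for the Euclidean norm gives
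\begin{equation}\label{convex}
\sum_\omega\Big(\sqrt{q\,\nu_s((\omega,1)\cap\cE)}-\sqrt{p\,\nu_s((\omega,0)\cap\cE)}\Big)^2\le\mu(\one_\cE\Var_xF_{j+1}).
\end{equation}
If $\cE$ depends only on $\omega$, the left side equals $\mu(\one_\cE\Var_xF_j)$. Define non-negative numbers by
\[
a_1^2=q\,\nu_s(\omega,1),\qquad a_0^2=p\,\nu_s(\omega,0),
\]
and define $b_1\le a_1$ and $b_0\le a_0$ in the same way after intersecting with $\{c_x^\Lambda=1\}$. The forward equation gives
\[
\frac d{ds}H_j=\sum_{x\in B_j}\sum_\omega\Phi(x,\omega),\qquad\Phi=2(b_1^2-b_0^2)\log\frac{a_0}{a_1}.
\]

If $c_x^\Lambda$ is a function of $\omega$, then $b_i=c_x^\Lambda a_i$ and $\Phi\le-4c_x^\Lambda(a_1-a_0)^2$. This applies in particular when $d(y,x)<2j\ell$, so these sites contribute at most $-4I_{j-1}$ in total.

Any other site $x$ satisfies $d(y,x)=2j\ell$ and $c_x^\Lambda=c_x$. Suppose that $\Phi>0$. Then $b_1>b_0$ and $a_0>a_1$, or the same holds with the indices exchanged. By symmetry we consider the first case. With $Z=b_1\log(a_0/a_1)$,
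\[
\Phi\le4(b_1-b_0)Z\le2(b_1-b_0)^2+2Z^2 .
\]
Since $b_1\le a_1$ and $\log w\le\ell+e^{-\ell}w$, we have the two bounds
\[
Z\le a_0-a_1,\qquad Z\le b_1\log(a_0/b_1)\le\ell b_1+e^{-\ell}a_0 .
\]
Let $x_1,\dots,x_\ell$ be the first sites after $x$ on a geodesic from $x$ to $y$, and let $\cE'$ be the event that one of them is empty. We use the first bound for $\omega\in\cE'$ and the second for $\omega\notin\cE'$. With $\cE''=\{c_x=1\}\setminus\cE'$, inequality \eqref{convex} yields
\[
\sum_\omega\Phi\le2\mu(c_x\Var_xF_{j+1})+2\mu(\one_{\cE'}\Var_xF_{j+1})+4\ell^2\mu(\one_{\cE''}F_{j+1}^2)+4e^{-2\ell}.
\]
The event $\cE''$ has $\mu$-probability at most $p^\ell$, and it forces a zero in the connected set $\Gamma_x=\cN_x\cup\{x,x_1,\dots,x_\ell\}$. By Lemma \ref{paths},
\[
\sum_\omega\Phi\le C\ell^4\cD_{\Gamma_x}(F_{j+1})+Ce^{-c\ell}.
\]
Each site belongs to at most $k\ell^D$ of the sets $\Gamma_x$. These sets lie in the annulus $B(y,2j\ell+1)\setminus B(y,2(j-1)\ell+1)$. By \eqref{convex}, $\cD_{B(y,2(j-1)\ell+1)}(F_{j+1})\ge I_{j-1}$, so the annulus contributes at most $I_j-I_{j-1}$ to $I_j$. This proves \eqref{balance}.

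Let $\rho=(K+1)/(K+4)$ and $H=\sum_{j\ge1}\rho^jH_j$. By polynomial growth, $\sum_j\rho^{j/2}|B_j|\le\ell^C$. Multiply \eqref{balance} by $\rho^j$, integrate in time and sum over $j$. Since $K-(K+4)\rho=-1$, we obtain for large $\ell$
\begin{equation}\label{H}
H(s)+\rho\int_0^sI_1(u)\,du\le H(0)+se^{-c\ell}.
\end{equation}
This extends to every $\nu$: apply it to $(1-\varepsilon)\nu+\varepsilon\mu$ and let $\varepsilon\to0$.

For (a), take $m\ge D+7$. Then $H_j(0)=0$ unless $2j\ell>\ell^m$, and for such $j$ we have $\rho^{j/2}\le e^{-\ell}$. Thus $H(0)\le e^{-c\ell}$. Now \eqref{H} bounds $H_1(s)$, and (a) follows from Pinsker's inequality.

For (b), Lemma \ref{paths}(b) gives $\nu_u(\cE)\le C\ell^D\mu(\cE)+C\ell^{2D}I_1(u)$. We conclude by \eqref{H} and $H(0)\le\ell^C$, increasing $m$ if necessary.
\end{proof}

\subsection{The distance to the nearest zero}
Fix $x$ and write $\xi_s=\xi^x_\Lambda(\sigma_s^\Lambda)$. The point of the next lemma is that $\varepsilon_0$ does not depend on $L$.

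\begin{Lemma}\label{advance}
There is $\varepsilon_0>0$ such that, for every large integer $L$, there is a time $T_*=T_*(L)$ with the following property. From any configuration with $\xi_0=n\in[2L,\infty)$, with probability at least $\varepsilon_0$, $\xi_s$ reaches $n-L$ by time $T_*$ and before reaching $n+1$.
\end{Lemma}

\begin{proof}
Choose a site $y$ at distance $n$ from $x$ that is empty or outside $\Lambda$, and a geodesic $y=y_0,y_1,\dots,y_n=x$. Let $\ell_0$ be a large constant, independent of $L$. For $\ell_0\le\ell\le L$ define
\[
\cF_\ell=\{y_\ell,\dots,y_{2\ell}\text{ are all filled}\},\qquad R_\ell=(\ell+1)^m,\qquad T_\ell=4\ell R_\ell^m .
\]
Outside $\cF_\ell$ we have $\xi^x_\Lambda\le n-\ell$.

Let $\nu$ have the same marginal as $\mu$ on $B(y,\ell^m)$. Once in $\cF_\ell$, the process stays there for a time $1/(\ell+1)$ with probability at least $1/e$. By Lemma \ref{entropy}(a), for some constant $c_1>0$,
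\begin{equation}\label{visit}
\bbP_\nu(\cF_\ell\text{ is visited by time }T_\ell)\le e(\ell+1)\int_0^{T_\ell+1}\nu_s(\cF_\ell)\,ds\le e^{-2c_1\ell}.
\end{equation}
Let $\cS_\ell$ be the set of $\eta$ such that, from every configuration agreeing with $\eta$ on $B(y,\ell^m)$, the set $\cF_\ell$ is visited by time $T_\ell$ with probability at most $e^{-c_1\ell}$. This event depends only on $B(y,\ell^m)$ and is disjoint from $\cF_\ell$. Extend each configuration of the ball to $V$, choosing an extension that violates the condition whenever there is one. Applying \eqref{visit} to the resulting law gives $\mu(\cS_\ell^c)\le e^{-c_1\ell}$.

For $\ell<L$, the event $\cE=\cS_{\ell+1}^c\cap\cF_\ell^c$ depends only on $B(y,R_\ell)$ and forces a zero there. Apply Lemma \ref{entropy}(b) with radius $R_\ell$ and $s=4R_\ell^m$. From any initial law, the expected time spent in $\cE$ during $[0,s]$ is at most $s/2$. So the process stays in $\cE$ throughout $[0,s]$ with probability at most $1/2$, and throughout $[0,T_\ell]$ with probability at most $2^{-\ell}$. Consequently, from any configuration in $\cS_\ell$, with probability at least $1-2^{-\ell}-e^{-c_1\ell}$, the process enters $\cS_{\ell+1}$ by time $T_\ell$ without visiting $\cF_\ell$.

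Take $\ell_0$ so large that these errors sum to at most $1/2$. By the strong Markov property, with probability at least $1/2$ the process goes from $\cS_{\ell_0}$ to $\cS_L$ within time $\sum_{\ell_0\le\ell<L}T_\ell$, with $\xi^x_\Lambda<n$ throughout. In $\cS_L$ we have $\xi^x_\Lambda\le n-L$.

It remains to reach $\cS_{\ell_0}$. We may assume $\mu(\cS_{\ell_0}^c)<q$, so there is $\omega\in\cS_{\ell_0}$ with $\omega(y)=0$. We prescribe all rings in $B(y,\ell_0^m)$ during $[0,1]$. First each site rings with coin $0$, in order of increasing distance from $y$. Then each $z\ne y$ rings with coin $\omega(z)$, in order of decreasing distance. This produces $\omega$ on the ball, while $\xi_s\le n$ throughout. Its probability is bounded below in terms of $q,k,D$ only.
\end{proof}

\begin{proof}[Proof of Proposition \ref{drift}]
Let $\theta=1+\varepsilon_0/2$, choose a large $L$ with $\theta^{-L}\le1/4$, and define $\lambda$ by $e^{-\lambda T_*}=1-\varepsilon_0/4$. If $\xi_0=n\ge2L$, let $\tau$ be the minimum of $T_*$ and the hitting time of $\{n-L,n+1\}$. By Lemma \ref{advance},
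\[
\bbE_\eta\big[e^{\lambda\tau}\theta^{\xi_\tau}\big]\le e^{\lambda T_*}\big(\varepsilon_0\theta^{-L}+(1-\varepsilon_0)\theta\big)\theta^n\le\theta^n .
\]
Repeat this step as long as it ends with $\xi\ge2L$. We get stopping times $\tau_i$ along which $e^{\lambda\tau_i}\theta^{\xi_{\tau_i}}$ is a supermartingale. They do not accumulate, since $\xi$ has finitely many jumps in bounded time.

Let $\zeta=\inf\{u:\xi_u<2L\}$. On $\{\zeta>s\}$, the first $\tau_i\ge s$ satisfies $\xi_s\le\xi_{\tau_i}+L+1$. By optional stopping,
\begin{equation}\label{excursion}
\bbE_\eta[\theta^{\xi_s};\zeta>s]\le\theta^{L+1}\theta^{\xi_0}e^{-\lambda s}.
\end{equation}
On $\{\zeta\le s\}$, decompose according to the last interval $[j,j+1]\cap[0,s]$, with $j$ an integer, during which $\xi$ takes a value below $2L$. By \eqref{chain} and the strong Markov property, the expectation of $\theta^\xi$ at the end of this interval, on the event that such a value was taken in it, is at most $C$. Applying \eqref{excursion} from that time on, the $j$-th term is at most $Ce^{-\lambda(s-j)}$. Summing over $j$ gives \eqref{lyap}.
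\end{proof}

\section{Proof of the Main Theorem}\label{proofmain}

We return to the notation of Section \ref{finite}. The two upper bounds in Theorem \ref{main} correspond to two choices of $U$ in Proposition \ref{reduction}.

\subsection{Exponential convergence}
Take $M=v$ and $U=\log\sum_{x\in\Lambda}\theta^{\xi_\Lambda^x}$. By \eqref{lyap},
\[
\bbE_\eta e^{U(\sigma_T^\Lambda)}\le C|\Lambda|+Ce^{-\lambda T}e^{U(\eta)}.
\]
We always have $e^U\ge|\Lambda|$, and $e^U\ge\theta^\ell$ when $N>0$. Hence \eqref{U} holds for some $\beta=\beta(q,k,D)>0$.

Let $\xi^o(\eta)\le t$ and $t_1=\kappa(4v+1)t$. For $x\in\Lambda$ we have $\xi^x(\eta)\le(4v+1)t$. Since $\xi^x_\Lambda\le\xi^x$, Proposition \ref{drift} for the infinite volume process gives $\bbE_\eta e^{U(\sigma_{t_1})}\le C|\Lambda|$. Let $f$ be supported in $B(o,t)$, with $\mu(f)=0$. At time $t_1$ we apply \eqref{speed} and Proposition \ref{reduction}, with $s=t$ and $u=t/2$. Since
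\[
\|P^\Lambda_{t/2}f\|_2\le(e^{-\gamma t/2}+e^{-vt})\|f\|_\infty ,
\]
we get $|P_{t_1+t}f(\eta)|\le e^{-ct}\|f\|_\infty$ for large $t$. Here we used that $\gamma$ is bounded below in terms of $q,k,D$ \cite[Theorem 6.1]{BCMRT}. Rescaling $t$ and integrating with respect to $\nu$ proves Theorem \ref{main}(i).\qed

\subsection{The sharp upper bound}
The upper bound in Theorem \ref{main}(ii) follows from the next proposition: take $g=f-\mu(f)$ and $M\ge2\gamma$, and let $\delta\to0$.

\begin{Proposition}\label{transfer}
Assume \eqref{iso} and let $\nu$ have sublinear holes. Fix $\delta\in(0,1)$ and $M\ge v$. For all large $t$ and all $g$ supported in $B(o,Mt)$,
\[
|\bbE_\nu g(\sigma_t)|\le e^{t^{4/5}}\|P_{(1-\delta)t}\,g\|_2+e^{-Mt/2}\|g\|_\infty .
\]
\end{Proposition}

\begin{proof}
Set
\[
\beta=\frac{2(M+2)}\delta,\qquad\Theta=\frac{5D\kappa\beta}\iota,\qquad U=\Theta\,(N+\sqrt t)^{1/D}.
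\]

We first check \eqref{U}. By Lemma \ref{erosion} and concavity,
\[
U(\sigma_T^\Lambda)\le\Theta(N_{2\ell}(\eta)+\sqrt t)^{1/D}+C\Theta\ell^Dt^{-(1-1/D)/2}J .
\]
For large $t$ the last term is at most $J$, so that
\begin{equation}\label{step}
\bbE_\eta e^{U(\sigma_T^\Lambda)}\le2\exp\big\{\Theta(N_{2\ell}(\eta)+\sqrt t)^{1/D}\big\}\le2e^{U(\eta)}.
\end{equation}
This is enough when $N(\eta)\le\sqrt t$.

Suppose now that $N=N(\eta)>\sqrt t$. The boundary of $\{x:\xi_\Lambda^x>r+1\}$ is contained in $\{x:\xi_\Lambda^x=r+1\}$. Hence \eqref{iso} gives $N_r-N_{r+1}\ge\iota N_{r+1}^{1-1/D}$, and therefore $N-N_{2\ell}\ge\iota\ell N_{2\ell}^{1-1/D}$. It follows that
\[
N-N_{2\ell}\ge\iota\ell(N/2)^{1-1/D}.
\]
Indeed, this is immediate if $N_{2\ell}\ge N/2$, and otherwise it holds because $(N/2)^{1/D}\ge\iota\ell$ for large $t$. By concavity,
\[
(N+\sqrt t)^{1/D}-(N_{2\ell}+\sqrt t)^{1/D}\ge\frac{N-N_{2\ell}}{D(2N)^{1-1/D}}\ge\frac{\iota\ell}{4D}.
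\]
The middle term of \eqref{step} is thus at most $2e^{U(\eta)-5\beta T/4}$, and \eqref{U} holds.

Next we show that $U$ quickly falls below $t$. Let $\varepsilon>0$ be small. By \eqref{holes}, outside an event of probability $e^{-Mt}$, initially $\xi^x_\Lambda\le\varepsilon t$ for all $x$. Let $r_i=2^i\ell$, and let $I$ be the least integer with $r_I\ge\varepsilon t$. Apply Lemma \ref{erosion} on consecutive time intervals of lengths $\kappa r_I,\kappa r_{I-1},\dots,\kappa r_0$, with $r=r_I,r_{I-1},\dots,r_0$. The total time is $t_0\le4\kappa\varepsilon t$. At scale $r_i$ we have $J\le Mt/(cr_i)$, except with probability $e^{-Mt}$. So, outside an event of probability $(I+2)e^{-Mt}$,
\[
N(\sigma^\Lambda_{t_0})\le CMt\sum_{i\le I}r_i^{D-1}\le CM\varepsilon^{D-1}t^D .
\]
Since $D>1$, we can fix $\varepsilon$ so that $t_0\le\delta t/2$ and so that this bound implies $U(\sigma^\Lambda_{t_0})\le t$.

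At time $t_0$ we apply Proposition \ref{reduction} with $s=t-t_0$ and $u=\delta t-t_0$. Then $s-u=(1-\delta)t$ and $U-\beta u\le-(M+1)t$. Two applications of \eqref{speed} replace $P^\Lambda$ by $P$. The error terms add up to at most $e^{-Mt+o(t)}\|g\|_\infty$.
\end{proof}

\subsection{A dual process and the lower bounds}\label{dual}
The duality below is analogous to that of the biased annihilating branching process \cite{SL}. The positivity of FA1f on centered monomials is also exploited in \cite{GM}.

For a finite non-empty set $B$ let $\psi_B=\prod_{x\in B}\psi_x$, where $\psi_x=(\sigma(x)-p)/q$. Then $\cL\psi_B=-\sum_{x\in B}c_x\psi_B$. Since $\sigma(y)\psi_y=\sigma(y)=p+q\psi_y$,
\[
\cL\psi_B=\sum_{x\in B}\Big[\psi_{B\setminus\cN_x}\prod_{y\in\cN_x}(p+q\psi_y)-\psi_B\Big].
\]
As a function of $B$, the right side is given by the generator of a Markov chain $A_t$ on finite non-empty sets. In this chain each $x\in A_t$ rings at rate one. When it does, each neighbour of $x$ is independently placed in the set with probability $q$, and out of it otherwise. We denote by $\mathbf P_B$ the law of the chain started from $B$. The chain is irreducible, because any site adjacent to a point of the set can be added or removed.

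The functions $e_B=(q/p)^{|B|/2}\psi_B$ form an orthonormal basis of the space $\cH$ of mean zero functions in $L^2(\mu)$. For $t>0$, and for every product measure $\nu$ such that $z_x=\nu(\psi_x)\in[-1,1]$ for all $x$,
\begin{gather}
k_t(B,B'):=\langle P_te_B,e_{B'}\rangle=(q/p)^{(|B|-|B'|)/2}\,\mathbf P_B(A_t=B')>0,\label{kernel}\\
\bbE_\nu\psi_B(\sigma_t)=\mathbf E_B\prod_{x\in A_t}z_x .\label{duality}
\end{gather}
Indeed, if only finitely many sites are allowed to ring, these identities follow by exponentiating a finite matrix. One passes to the limit using \eqref{chain}, which also controls the spread of $A_t$.

Let $\nu$ be Bernoulli($p'$), with $z=(p'-p)/q\in(0,1)$. By \eqref{duality},
\[
\bbE_\nu\sigma_t(o)-p\ge qz\,k_t(\{o\},\{o\}).
\]
By the spectral theorem, $-t^{-1}\log k_t(B,B)$ converges to the bottom of the spectral measure of $-\cL$ at $e_B$. The infimum of these limits over $B$ is $\gamma$. They do not depend on $B$, since $k_{t+2}(B,B)\ge k_1(B,B')^2k_t(B',B')$. So they all equal $\gamma$, and the proof of Theorem \ref{main} is complete.\qed

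\begin{proof}[Proof of Remark \ref{needed}]
For large $t$, the chain started from $\{o\}$ lies in $B(o,2vt)$ at time $t$ with probability at least $1/2$. On $\bbZ$ this gives $\bbE_\nu\psi_o(\sigma_t)\ge\frac12z^{4vt+1}$ for $z\in(0,1)$. The rate is at most $4v|\log z|$, which tends to $0$ as $p'\to1$.

On $\bbZ^d$, sample from $\mu$ and then fill $B(o,R)$, where $R$ is an independent exponential variable of parameter $\varepsilon$. This law satisfies the hypothesis of \cite{BCMRT}. By \eqref{duality}, $\bbE_\nu\psi_o(\sigma_t)$ is the probability that $A_t\subset B(o,R)$, which is at least $\frac12e^{-2\varepsilon vt}$.
\end{proof}

\section{The bottom of the spectrum and the exact asymptotics}\label{spectrum}

In this section $\cG=\bbZ^d$ with $d\ge2$. For $F\in\cH$ we write $F(B)=\langle F,e_B\rangle$. Let $\Pi$ be the orthogonal projection onto the closed span of the $e_B$ with $|B|\ge2$.

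\begin{Proposition}\label{band}
There is $\gamma_2>\gamma$ such that $\|\Pi P_1\Pi\|=e^{-\gamma_2}$.
\end{Proposition}

We first show that sets $B$ which are large, or which have two distant parts, have energy at least $2\gamma$. We combine these cases by the IMS localization formula, as in the proof of the HVZ theorem for Schr\"odinger operators \cite[Chapter 3]{CFKS}.

\begin{Lemma}\label{ims}
There is a union $\cK$ of finitely many translation classes of finite sets such that, for every $F\in\cH$ in the domain of $\cD$,
\[
\cD(F)\ge\tfrac54\gamma\|F\|_2^2-2\gamma\sum_{B\in\cK}F(B)^2 .
\]
\end{Lemma}

\begin{proof}
Local functions form a core, so we may assume that $F$ is local.

\emph{Large sets.} Let $n_i(B)$ be the number of lines parallel to the $i$-th axis that meet $B$. For such a line $\Gamma$, \eqref{east} gives
\[
\cD_\Gamma(F)\ge\gamma_E\,\mu(\Var_\Gamma F)=\gamma_E\sum_{B\cap\Gamma\ne\emptyset}F(B)^2 .
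\]
Hence $\cD(F)\ge\gamma_E\sum_Bn_i(B)F(B)^2$. A site is determined by its lines in directions $1$ and $2$, so $n_1n_2\ge|B|$. Averaging over $i=1,2$, we get $\cD(F)\ge\gamma_E\sum_B\sqrt{|B|}F(B)^2$. Thus there is $n_0$ such that $\cD(F)\ge2\gamma\|F\|_2^2$ whenever $F$ is carried by sets with $|B|>n_0$.

\emph{Split sets.} For a hyperplane $h=\{x_i=j\}$, $j\in\bbZ$, let $w_h(B)=d(B,h)$ if $B$ has points strictly on both sides of $h$, and $w_h(B)=0$ otherwise. Suppose that $F$ is carried by sets with $w_h(B)>0$, and let $V_\pm$ be the two open half spaces. For fixed $\sigma_{V_-}$, $F$ is a mean zero function of $\sigma_{V_+}$. The constraints in $V_+$ do not involve $V_-$. Therefore $\cD_{V_+}(F)\ge\gamma\|F\|_2^2$. The same is true for $V_-$, so again $\cD(F)\ge2\gamma\|F\|_2^2$.

\emph{Localization.} For a large $n$ consider the vectors
\[
w(B)=\big(n,\ (|B|-n_0)_+^2,\ (w_h(B))_h\big),\qquad\chi(B)=w(B)/|w(B)| ,
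\]
where $|w|$ is the Euclidean norm. Let $\chi_0=n/|w|$ be the first component of $\chi$, and let $\chi_iF$ be the function with coefficients $\chi_i(B)F(B)$. Put $H(B,B')=\langle-\cL e_B,e_{B'}\rangle$. Since $|\chi|=1$,
\begin{equation}\label{IMS}
\sum_i\cD(\chi_iF)=\cD(F)-\frac12\sum_{B,B'}H(B,B')F(B)F(B')\,|\chi(B)-\chi(B')|^2 .
\end{equation}
The matrix $H$ is symmetric, its off-diagonal entries correspond to jumps of $A_t$, and $\sum_{B'}|H(B,B')|\le C|B|$.

Let $\Delta$ be the diameter of $B$ in the supremum norm, and $g=\Delta/|B|$. The projection of $B$ on some axis has a gap of length at least $g$, so $\sum_hw_h(B)^2\ge cg^3-C$. For large $n$ it follows that
\[
|w(B)|^2\ge cX,\qquad X:=n^2+|B|^4+g^3 .
\]
In a jump from $B$ to $B'$, the cardinality changes by at most $2d$, and the Hausdorff distance between the two sets is at most one. So each $w_h$ changes by at most one, and at most $C(\Delta+1)$ of them change. Using $|\chi(B)-\chi(B')|\le2|w(B)-w(B')|/|w(B)|$, we obtain
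\[
|B|\,|\chi(B)-\chi(B')|^2\le C\,\frac{|B|^3+|B|^2g}X\le CX^{-1/6}\le Cn^{-1/3}.
\]
We fix $n$ so that the last term of \eqref{IMS} is at most $\frac\gamma2\|F\|_2^2$ in absolute value. By the first two steps, $\cD(\chi_iF)\ge2\gamma\|\chi_iF\|_2^2$ for every $i\ne0$. Hence
\[
\cD(F)\ge\tfrac32\gamma\|F\|_2^2-2\gamma\|\chi_0F\|_2^2 .
\]
Take $\cK=\{B:\chi_0(B)^2>1/8\}$. Both $|B|$ and $\Delta$ are bounded on $\cK$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{band}]
Suppose not. Then there are unit vectors $F_n=\Pi F_n$ with $\langle F_n,P_1F_n\rangle\to e^{-\gamma}$. By \eqref{kernel} we may assume that their coefficients are non-negative. Their spectral measures concentrate at $\gamma$, so $G_n=e^\gamma P_1F_n$ satisfies $\|G_n-F_n\|_2\to0$ and $\cD(G_n)\to\gamma$. Lemma \ref{ims}, applied to $G_n$, gives $\liminf_n\sum_{B\in\cK}F_n(B)^2\ge1/8$.

On the other hand, $G_n(\{x\})\ge k_1(\{0\},B)F_n(B+x)$ for all $B$ and $x$. As $\cK$ consists of finitely many classes, $\sum_xG_n(\{x\})^2$ is bounded away from zero for large $n$. But this sum is at most $\|G_n-F_n\|_2^2$, a contradiction.
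\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}]
\emph{Fourier decomposition.} Let $\cR$ be a set of representatives of the translation classes of finite non-empty sets, with $\{0\}\in\cR$. For $\alpha\in[-\pi,\pi]^d$ and $B,B'\in\cR$ put
\[
\hat F(\alpha)(B)=\sum_xe^{-i\alpha\cdot x}F(B+x),\qquad Q_t(\alpha)(B,B')=\sum_xe^{-i\alpha\cdot x}k_t(B+x,B').
\]
By Plancherel's theorem, $F\mapsto\hat F$ identifies the complexification of $\cH$ with $L^2([-\pi,\pi]^d;\ell^2(\cR))$, and $P_t$ acts as multiplication by $Q_t(\alpha)$. By \eqref{kernel} and the symmetry of $k_t$, the series defining $Q_t(\alpha)$ converge absolutely. Its entries are therefore continuous in $\alpha$. So the bounds
\[
0\le Q_t(\alpha)\le e^{-\gamma t},\qquad\Pi Q_1(\alpha)\Pi\le e^{-\gamma_2},
\]
which hold for almost every $\alpha$, hold for every $\alpha$. The semigroup property also holds for every $\alpha$, so $Q_t(\alpha)=Q_1(\alpha)^t$.

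In $\ell^2(\cR)$ the range of $\Pi$ has codimension one. By the min-max principle, the spectral subspace of $Q_1(\alpha)$ above $e^{-\gamma_2}$ has dimension at most one. Hence
\begin{equation}\label{rankone}
\big\|Q_t(\alpha)-r(\alpha)^t\,\phi_\alpha\phi_\alpha^*\big\|\le e^{-\gamma_2t},
\end{equation}
where $0\le r(\alpha)\le e^{-\gamma}$ and $\phi_\alpha$ is a unit vector or zero. The entries of $Q_1(0)$ dominate those of $Q_1(\alpha)$ in modulus, so $\|Q_1(0)\|=e^{-\gamma}=r(0)$. We can take $\phi_0\ge0$. Moreover $\phi_0(\{0\})>0$, because $\Pi Q_1(0)\Pi\le e^{-\gamma_2}$.

\emph{Cancelling the lowest band.} Let $f$ be local with $\mu(f)=0$, and let $f_0=e_{\{0\}}=(\sigma(0)-p)/\sqrt{pq}$. From now on constants may depend on $f$ and $\nu$. Define
\[
m_f(x,t)=\langle P_tf,e_{\{x\}}\rangle,\qquad\hat m_f(\alpha,t)=\sum_xe^{-i\alpha\cdot x}m_f(x,t).
\]
Then $\hat m_f(\alpha,t)=(Q_t(\alpha)\hat f(\alpha))(\{0\})$. By \eqref{rankone}, uniformly in $\alpha$,
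\begin{equation}\label{m}
\hat m_f(\alpha,t)=r(\alpha)^t\,\phi_\alpha(\{0\})\,\phi_\alpha^*\hat f(\alpha)+O(e^{-\gamma_2t}).
\end{equation}
Let $\tau_x$ denote translation, so that $\tau_xe_B=e_{B+x}$, and consider
\[
g_t=\sum_x\big[m_{f_0}(x,t)\,\tau_xf-m_f(x,t)\,\tau_xf_0\big],\qquad\hat g_t=\hat m_{f_0}\hat f-\hat m_f\hat f_0 .
\]
By \eqref{m}, $\|\hat g_t(\alpha)\|=O(e^{-\gamma t})$. In $\phi_\alpha^*\hat g_t(\alpha)$ the two leading terms cancel, leaving $O(e^{-\gamma_2t})$. So \eqref{rankone} gives
\[
\|P_sg_t\|_2\le Ce^{-(\gamma+\gamma_2)s},\qquad s\le t .
\]

By \eqref{kernel}, $\sum_x|m_f(x,t)|\le C$. By \eqref{chain}, for large $M$ the terms with $d(0,x)>Mt/2$ contribute at most $Ce^{-Mt/2}$ to this sum. The same holds for $f_0$. Thus $g_t$ is bounded, and it is within $Ce^{-Mt/2}$, in supremum norm, of a function supported in $B(0,Mt)$. We apply Proposition \ref{transfer} to that function. As $M$ is arbitrarily large and $\delta$ is arbitrarily small,
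\[
|\bbE_\nu g_t(\sigma_t)|\le e^{-(\gamma+\gamma_2)t+o(t)}.
\]
Put $u_f(t)=\bbE_\nu f(\sigma_t)$. Since $\nu$ is translation invariant, the last bound reads
\[
|\hat m_{f_0}(0,t)\,u_f(t)-\hat m_f(0,t)\,u_{f_0}(t)|\le e^{-(\gamma+\gamma_2)t+o(t)}.
\]
Fix any $\gamma'\in(\gamma,\gamma_2)$. Divide by $\hat m_{f_0}(0,t)\sim\phi_0(\{0\})^2e^{-\gamma t}$. Using \eqref{m}, and the bound $|u_{f_0}(t)|\le e^{-\gamma t+o(t)}$ from Theorem \ref{main}, we find
\begin{equation}\label{ratio}
u_f(t)=b_0(f)\,u_{f_0}(t)+O(e^{-\gamma't}),\qquad b_0(f):=\frac{\phi_0^*\hat f(0)}{\phi_0(\{0\})}.
\end{equation}

\emph{Conclusion.} The function $\cL f_0$ is local and has mean zero, and
\[
\hat m_{f_0}(0,t+1)-\hat m_{f_0}(0,t)=\int_t^{t+1}\hat m_{\cL f_0}(0,s)\,ds .
\]
Comparing the leading terms given by \eqref{m} shows that $b_0(\cL f_0)=-\gamma$. Since $u_{\cL f_0}=u_{f_0}'$, equation \eqref{ratio} yields $u_{f_0}'=-\gamma u_{f_0}+O(e^{-\gamma't})$. Hence $e^{\gamma t}u_{f_0}(t)$ converges, with error $O(e^{-(\gamma'-\gamma)t})$. Together with \eqref{ratio}, this proves the expansion, with
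\[
a(\nu)=\sqrt{pq}\,\lim_{t\to\infty}e^{\gamma t}u_{f_0}(t),\qquad b(f)=\frac{b_0(f-\mu(f))}{\sqrt{pq}} .
\]

Finally let $\nu$ be Bernoulli($p'$) with $|z|<1$. By \eqref{duality},
\[
a(\nu)=\lim_{t\to\infty}\sum_{n\ge1}q\,e^{\gamma t}\,\mathbf P_{\{0\}}(|A_t|=n)\,z^n .
\]
These power series have non-negative coefficients, and we have just shown that they converge as $t\to\infty$ for every $z\in[0,1)$. They are therefore locally bounded in the unit disc. By Vitali's theorem they converge locally uniformly there, so their coefficients converge to numbers $a_n\ge0$. Since $\mathbf P_{\{0\}}(|A_t|=1)=\hat m_{f_0}(0,t)$, we have $a_1=q\,\phi_0(\{0\})^2>0$.
\end{proof}

\end{document}
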